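# Augmenting Small Vertex Connectivity Optimally in Near-Linear Time, and Estimating the Optimum with Few Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

The *vertex connectivity augmentation* problem asks for a smallest set of new edges that makes a given graph $k$-vertex-connected. We solve it exactly in near-linear time for every fixed $k$, in undirected and in directed graphs. Previously, such running times were known only for $k\le4$ in undirected graphs and for $k=1$ in directed graphs. For other fixed $k$, the known bounds were $O(n^5)$ [Jackson, Jordán 2005] and $O(n^7)$ [Végh, Benczúr 2008], respectively.

Our algorithms are Las Vegas. For directed graphs the expected time is $k^{O(1)}(m+n)\log^2n$, which is near-linear for all $k\le\operatorname{polylog}n$. For undirected graphs it is $O(m+k^5n\log^2n)+2^{k^{O(1)}}n$, and the exponential term pays only for the last $O(k^6)$ edges.

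We also estimate the optimum up to an additive error $\epsilon n$ with $(k/\epsilon)^{O(1)}$ queries, independently of the size and degrees of the graph. This gives tolerant testers for $k$-vertex connectivity.

Nanongkai, Saranurak and Yingchareonthawornchai showed how to decide in near-linear time whether the optimum is zero, and how to test whether it is zero or large. Our results extend both of these to the optimum itself.

## 1 Introduction

A graph with more than $k$ vertices is *$k$-connected* if it stays (strongly) connected after the removal of any $k-1$ vertices. We write $\mathrm{opt}(G)$ for the least number of edges whose addition makes $G$ $k$-connected. Deleting edges never helps, so $\mathrm{opt}(G)$ is also the distance of $G$ from $k$-connectivity in the sense of property testing.

Deciding whether $\mathrm{opt}(G)=0$ is now well understood. Local flow algorithms do it in near-linear time for small $k$ [NSY19, FY19]. Later work gave almost-linear time for all $k$ in undirected graphs [LNP+21], linear time for fixed $k$ in undirected graphs [Kor25], and time $km^{1+o(1)}$ in directed graphs [Mos26, Qua26]. To our knowledge, this progress has not reached the problem of *repairing* a graph optimally. This paper addresses that problem.

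**Undirected Graphs.** The study of augmentation goes back to Eswaran and Tarjan [ET76]. Algorithms tailored to one value of $k$ take linear or nearly linear time for $k\le4$; see [RG77, HR91, Hsu00]. Jackson and Jordán [JJ05] handled every fixed $k$, in time $O(n^5+f(k)n^3)$ for an exponential function $f$. Végh [Vég11] gave a polynomial algorithm for all $k$ when $G$ is already $(k-1)$-connected.

**Theorem 1.1 (Main Result).** *There is a Las Vegas algorithm that, given an undirected graph $G$ with $n>k$ vertices and $m$ edges, finds a smallest set of edges making $G$ $k$-connected in expected time*
$$O(m+k^5n\log^2n)+(2k)^{O(k^6)}n .$$
*Within the first term, it finds all but $O(k^6)$ edges of an optimal solution, and $O(k^6)$ vertices among which the remaining edges can be chosen.*

We do not obtain polynomial dependence on $k$ here. Whether the undirected problem is in P when $k$ is part of the input is a long-standing question that this paper leaves open.

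**Directed Graphs.** The case $k=1$ takes linear time [ET76]. Frank and Jordán [FJ95] proved a min-max theorem for all $k$ and derived a polynomial algorithm from the ellipsoid method. Combinatorial algorithms were given for fixed $k$ in [FJ99], and for all $k$, in time $O(n^7)$, in [VB08].

**Theorem 1.2.** *There is a Las Vegas algorithm that, given a directed graph $G$ with $n>k$ vertices and $m$ arcs, finds a smallest set of arcs making $G$ $k$-connected in expected time*
$$O(k^3(m+kn)\log^2n)+k^{O(1)}(m+n).$$

**Estimating the Distance to $k$-Connectivity.** In the incidence-list model, an algorithm may sample a random vertex and ask for the degree or the $i$-th neighbor of a vertex (in either direction, for directed graphs). The testers of [NSY19, FY19] separate $\mathrm{opt}(G)=0$ from $\mathrm{opt}(G)\ge\epsilon m$ with $(k/\epsilon)^{O(1)}$ queries. See [PPRV26] for recent work on testing edge connectivity. Distance estimation and tolerant testing have been studied for edge connectivity [MR09, CGR13]. We obtain them for vertex connectivity.

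**Theorem 1.3.** *For directed and undirected graphs of arbitrary degrees, $(k/\epsilon)^{O(1)}$ queries suffice to output, with probability at least $2/3$, a number within $\epsilon n$ of $\mathrm{opt}(G)$.*

| Problem, for fixed $k$ | Earlier work | This paper |
|---|---|---|
| Undirected augmentation | $O(n^5)$ [JJ05] | $O(m+n\log^2n)$ |
| Directed augmentation | $O(n^7)$ [VB08] | $O((m+n)\log^2n)$ |
| With $\mathrm{poly}(1/\epsilon)$ queries | zero or far [NSY19, FY19] | $\mathrm{opt}\pm\epsilon n$ |

**Techniques and Credit.** We follow the classical *splitting-off* scheme [Fra92, Jor95, JJ05]. It first places a minimum number of half-edges, which we call *stubs*, so that no set is deficient. It then joins stubs in pairs while keeping this property. We use the min-max formulas of [FJ95, FJ99, JJ05] as black boxes. Lemmas 5.1 and 5.2 are versions of uncrossing arguments from [Jor95, CT99, JJ05], and we prove them in the form we need. For edge connectivity, fast splitting-off was developed in [BK00, CLP22].

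There are three new ingredients.

1. We place the stubs greedily in a random order. The unprocessed vertices then serve as random sinks, so that each flow is local, in the spirit of [NSY19, FY19].
2. We join a large random batch of pairs at once. A single further run of the greedy algorithm identifies pairs whose removal makes the whole batch valid, and a constant fraction of the batch survives.
3. In undirected graphs, a separator with many components can be the true obstacle. We show that one of five simple ways to choose the batch handles all such separators simultaneously.

## 2 Preliminaries

Input graphs are simple and have $n>k$ vertices. An undirected edge counts as two opposite arcs, and $G^R$ is $G$ with its arcs reversed. Let $N(X)$ be the set of out-neighbors of $X$ outside $X$, and let $N[X]=X\cup N(X)$. The function $|N(\cdot)|$ is submodular.

A *separation triple* $(A,S,B)$ is a partition of $V$ with $A,B\ne\emptyset$ and no arc from $A$ to $B$. It is *deficient* if $|S|<k$. A graph is $k$-connected exactly when it has no deficient triple.

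**Stubs and covers.** A vector $s:V\to\mathbb Z_{\ge0}$ places $s(v)$ distinguishable *stubs* at $v$. We identify a stub with its vertex when this causes no confusion. The *slack* of a set $X$ is
$$\sigma(X)=|N(X)|+s(X)-k .$$
We call $s$ a *cover* if $\sigma(X)\ge0$ for all nonempty $X$. A nonempty set of slack $0$ is *tight*. By submodularity, the union and intersection of two intersecting tight sets of a cover are tight. Hence the maximal tight sets are disjoint.

Let $\tau(G)$ be the maximum of $\sum_i(k-|N(X_i)|)$ over families of disjoint nonempty sets. Every cover has at least $\tau(G)$ stubs, and adding edges cannot increase $\tau$. Let $t(G)$ be the same maximum over sets with $N[X_i]\ne V$. Then
$$t(G)\le\tau(G)\le\max\{t(G),k^2\}.\tag{1}$$
Indeed, take an optimal family with positive terms. If it has a member $X$ with $N[X]=V$, then its other members lie in $N(X)$, so it has at most $k$ members.

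**Min-max formulas.** We use the following two results.

**Theorem 2.1 (Frank and Jordán [FJ95, FJ99]).** *Let $G$ be directed.*

(a) *$\mathrm{opt}(G)$ is the minimum of $\sum z_{uv}$ over real vectors $z\ge0$ with $z(A,B)\ge k-|S|$ for every separation triple $(A,S,B)$. Here $z(A,B)=\sum_{u\in A,v\in B}z_{uv}$. The indicator vector of any arc set making $G$ $k$-connected is feasible.*

(b) *$\mathrm{opt}(G)\ge\max\{t(G),t(G^R)\}$, with equality if $\mathrm{opt}(G)\ge2k^2$.*

For undirected $G$ and $|K|=k-1$, let $b(K)$ be the number of components of $G-K$. Put
$$\delta(K)=\max\bigl(\{0\}\cup\{k-\deg z:z\in K\}\bigr),\qquad \beta(G)=\max_{|K|=k-1}\bigl(b(K)+\delta(K)-1\bigr).$$

**Theorem 2.2 (Jackson and Jordán [JJ05]).** *There is an absolute constant $c$ such that every undirected $G$ satisfies $\mathrm{opt}(G)\ge\max\{\lceil t(G)/2\rceil,\beta(G)\}$, with equality if $\mathrm{opt}(G)\ge ck^6$.*

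Every component of $G-K$ has fewer than $k$ neighbors, so $b(K)\le\tau(G)$. Consequently, for undirected $G$,
$$\mathrm{opt}(G)\le\max\{ck^6,\tau(G)+k\}.\tag{2}$$

**The split network.** Fix a source vertex $v$. Replace each $w\ne v$ by an arc $w_{\rm in}\to w_{\rm out}$ of capacity $1$, and put $v_{\rm in}=v_{\rm out}=v$. Replace each arc $uw$ by an arc $u_{\rm out}\to w_{\rm in}$ of infinite capacity.

For $X\ni v$, let $\hat X$ consist of both nodes of each vertex of $X$ and the in-nodes of $N(X)$. The capacity leaving $\hat X$ is $|N(X)|$. Any node set whose out-nodes are exactly those of $X$ has at least this capacity. If we join each $w_{\rm out}$ to a sink by an arc of capacity $s(w)$, the maximum flow therefore has value
$$\min_{X\ni v}\bigl(|N(X)|+s(X)\bigr).\tag{3}$$

## 3 Covers by local flows

In this section, we extend any stub vector to a cover in near-linear time.

**Theorem 3.1.** *Given a directed graph $H$ with $n$ vertices and $m$ arcs and a stub vector $s$, one can compute the following in expected time $O(k^2(m+n)\log n)$:*

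- *a vector $x:V\to\{0,\dots,k\}$ such that $s+x$ is a cover;*
- *disjoint sets $X_1,\dots,X_q$, each tight for $s+x$ and each with $x(X_i)>0$, whose union contains the support of $x$.*

For $s=0$ we get $x(V)=\sum_i(k-|N(X_i)|)\le\tau(H)$. So $x$ has exactly $\tau(H)$ stubs, and each of them lies in a tight set. We call it a *minimum cover*.

**Algorithm 1.**

1. Set $x(w)=k$ and $d(w)=1+\deg^{\rm out}(w)$ for all $w$. Give each $w$ an independent exponential key of rate $d(w)$.
2. For each vertex $v$, in decreasing order of key:
   - (a) Set $x(v)=0$. Use at most $k$ augmenting paths to compute the value $\lambda$ of (3) for the vector $s+x$, capped at $k$.
   - (b) Set $x(v)=k-\lambda$. If $\lambda<k$, record a minimizer $Y_v$ of (3).
3. Merge overlapping recorded sets, and return the results as $X_1,\dots,X_q$.

Only the order of the keys matters. It can be generated by randomly permuting $d(w)$ copies of each $w$ and ranking vertices by their first copies.

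The vector $s+x$ is a cover after every iteration. If $\lambda<k$, then $Y_v$ contains no unprocessed vertex other than $v$, so $Y_v$ becomes tight and stays tight. Merging intersecting tight sets preserves tightness. This proves correctness.

**Lemma 3.2.** *Algorithm 1 can be implemented in expected time $O(k^2(m+n)\log n)$.*

*Proof.* Fix $v$ and condition on its key $\rho$. Each other vertex $w$ belongs to the set $U$ of unprocessed vertices independently, with probability $1-e^{-\rho d(w)}$. We compute the flow in two stages.

In the first stage we use only the sink arcs of $U$, which have capacity at least $k$. A search for an augmenting path *examines* $w$ when it reaches $w_{\rm out}$. If $w\in U$, the search ends successfully. Otherwise it scans the arcs leaving $w$. At most $k$ vertices of $U$ are examined in this stage.

When $w$ is first examined, its membership in $U$ is independent of the stage so far. Moreover,
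$$d(w)e^{-\rho d(w)}\le\bigl(1-e^{-\rho d(w)}\bigr)/\rho .$$
Summing over examined vertices shows that the scanned vertices other than $v$ have expected total $d$-weight at most $k/\rho$. An in-node has at most two outgoing residual arcs, so each search takes time linear in the weight scanned so far.

If a search fails, we enable the other sink arcs and continue augmenting. The set of nodes reachable from the source can now only shrink. The remaining searches therefore scan no new vertex, and the last one yields $Y_v$.

There are $O(k)$ searches in total. With $D=m+n$, the expected cost given $\rho$ is $O(k(d(v)+\min\{D,k/\rho\}))$. The density of $\rho$ is at most $d(v)$, so
$$\mathbb E\min\{D,k/\rho\}\le d(v)+\int_{1/D}^1\frac{k\,d(v)}\rho\,d\rho+k=O(k\,d(v)\log n).$$
Summing over $v$ gives the bound. Step 3 is linear in the total size of the recorded sets. ∎

The sets $X_i$ account for all negative slack, in the following sense.

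**Lemma 3.3.** *Let $\sigma$ be the slack function of $s$, and let $s+x$ be a cover with $x\ge0$. Let $X_1,\dots,X_q$ be disjoint sets that are tight for $s+x$ and together contain the support of $x$. Then every nonempty $Y$ satisfies*
$$\sigma(Y)\ge\sum_{i:\,Y\cap X_i\ne\emptyset}\sigma(Y\cap X_i).$$

*Proof.* Let $I$ index the sets that meet $Y$, and let $Y^+=Y\cup\bigcup_{i\in I}X_i$. Adding these sets to $Y$ one at a time, submodularity gives
$$\sigma(Y)+\sum_{i\in I}\sigma(X_i)\ge\sigma(Y^+)+\sum_{i\in I}\sigma(Y\cap X_i).$$
Also $\sigma(Y^+)\ge-x(Y^+)=-\sum_{i\in I}x(X_i)=\sum_{i\in I}\sigma(X_i)$. ∎

## 4 Splitting off in batches

In this section, we turn many stubs into arcs at the cost of one call to Theorem 3.1.

Let $s$ be a cover of a directed graph $H$. Consider a set $F$ of new arcs, each of which *uses* its own stub at its tail. Let $\sigma_F$ be the slack function of the unused stubs in $H+F$. We call $F$ *admissible* if the unused stubs form a cover of $H+F$.

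Removing an arc from $F$ returns a stub to every set containing its tail, and costs such a set at most one neighbor. Hence subsets of admissible sets are admissible.

A *link* for a pair of stubs consists of two arcs, one using each stub.

**Theorem 4.1.** *Let the stubs of a cover of $H$ be partitioned into groups of size at most two. Let $Q_1,Q_2$ be sets of at least $L\ge24k$ stubs each, and let a link be specified for each pair in $Q_1\times Q_2$. Suppose that at least half of these pairs are* good*, meaning that the two stubs lie in different groups and their link, on its own, is admissible.*

*Put $r=\lfloor L/(24k)\rfloor$. With one call to Theorem 3.1 and linear additional time, one can compute an admissible set $F$ of links that uses at most one stub of each group and satisfies $|F|\le r$ and $\mathbb E|F|\ge r/4$.*

**Algorithm 2.**

1. Sample $r$ pairs from $Q_1\times Q_2$ uniformly and independently.
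2. Discard each pair that lies within one group or shares a group with another sampled pair. Let $F_1$ be the links of the remaining pairs.
3. Apply Theorem 3.1 to $H+F_1$ and its unused stubs, obtaining $X_1,\dots,X_q$.
4. Return the links of $F_1$ that have neither tail in $\bigcup_iX_i$.

The next two lemmas prove the theorem.

**Lemma 4.2.** *The output is admissible.*

*Proof.* View $F_1$ as a set of arcs, and let $F'$ consist of those whose tails lie outside $\bigcup_iX_i$. The output is a subset of $F'$, so it suffices to show that $F'$ is admissible.

Fix a nonempty set $Y$, and let $Z_i$ range over the nonempty sets $Y\cap X_i$. Let $f_i$ be the number of arcs of $F_1$ with tail in $Z_i$, and let $R_i=N_{H+F_1}(Z_i)\setminus N_H(Z_i)$. Since we started from a cover,
$$\sigma_{F_1}(Z_i)=\sigma_\emptyset(Z_i)+|R_i|-f_i\ge|R_i|-f_i .$$

In passing from $F_1$ to $F'$, the set $Y$ regains $\sum_if_i$ stubs. Each neighbor that it loses is the head of an arc from some $Z_i$ and is not in $N_H(Y)$, so it belongs to $R_i$. Therefore
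$$\sigma_{F'}(Y)\ge\sigma_{F_1}(Y)+\sum_i(f_i-|R_i|)\ge\sigma_{F_1}(Y)-\sum_i\sigma_{F_1}(Z_i).$$
The right side is nonnegative by Lemma 3.3. ∎

**Lemma 4.3.** *Each sampled pair is returned with probability at least $1/4$.*

*Proof.* Condition on the pair being a particular good pair, with link $e$ and stubs at $u$ and $v$. By (3), the split network of $H+e$ has an integral flow of value $k$ from $u$ to the stubs not used by $e$. Let $W_u$ be the set of $k$ stubs at which this flow ends. Applying (3) to these stubs alone gives
$$|N_{H+e}(X)|+|\{\text{stubs of }W_u\text{ in }X\}|\ge k\qquad\text{for all }X\ni u.$$
Define $W_v$ in the same way.

The sets $W_u$, $W_v$ and the two groups of the pair contain at most $2k+4\le6k$ stubs. The other sampled pairs avoid all of these stubs with probability at least $1-12kr/L\ge1/2$.

In that event $e\in F_1$, and $\sigma_{F_1}(X)\ge0$ for every $X$ containing $u$ or $v$. Each $X_i$ has $\sigma_{F_1}(X_i)=-x(X_i)<0$, so it contains neither $u$ nor $v$. Thus $e$ is returned. ∎

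## 5 Vertex connectivity augmentation

In this section, we prove Theorems 1.1 and 1.2. Call a set $F$ of edges *safe* if
$$\mathrm{opt}(G+F)\le\mathrm{opt}(G)-|F|.$$
A safe set together with an optimal solution for $G+F$ is an optimal solution for $G$. Both algorithms add safe batches until a minimum cover has only $k^{O(1)}$ stubs, and then finish on the vertices that carry those stubs. Below, $C$ is a sufficiently large absolute constant.

### 5.1 Restricting the endpoints

**Lemma 5.1.** *Let $T^+$ and $T^-$ be the supports of covers of $G$ and $G^R$. If $G$ is directed, some optimal solution is contained in $T^+\times T^-$. If $G$ is undirected, some optimal solution has all its endpoints in $T^+$.*

*Proof.* Let $F$ be optimal, let $uv\in F$, and put $G'=G+F-uv$. Then $G'$ has a deficient triple, and each deficient triple $(A,S,B)$ of $G'$ has $u\in A$ and $v\in B$. In the undirected case we swap $A$ and $B$ to arrange this.

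Every separation triple of $G'$ has $|S|\ge k-1$. Otherwise $|A|+|B|\ge3$, and moving one of $u,v$ into $S$ would give a deficient triple of $G+F$.

Take two deficient triples of $G'$, with sides $(A,B)$ and $(A',B')$. Both $(A\cap A',B\cup B')$ and $(A\cup A',B\cap B')$ are the sides of separation triples. Their separators have total size $2k-2$, so both are deficient. Hence some deficient triple has a first side $A_0$ that is contained in the first side of every other.

Since $|N_G(A_0)|<k$, there is a vertex $u'\in A_0\cap T^+$. The edge $u'v$ destroys every deficient triple of $G'$, so it can replace $uv$. Treat all endpoints in this way, one at a time, using $G^R$ for the heads of arcs. ∎

### 5.2 Undirected graphs

Let $s$ be a minimum cover of $G$, and suppose that it has $M=\tau(G)\ge Ck^6$ stubs. We find a safe set of expected size $\Omega(M/k^2)$. Put $\eta=1/(100k)$.

The link of two stubs $u,v$ is the edge $uv$, regarded as two arcs. Let $A_u$ be the maximal tight set containing the stub $u$.

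A *petal* is a connected set $P$ with $|N(P)|<k$ and $s(P)\le2$. Its *base* is $N(P)$. Every petal contains a stub. We call it a *leaf* if $s(P)=1$ and a *bud* if $s(P)=2$. The base of a leaf has size $k-1$, and the base of a bud has size $k-1$ or $k-2$.

Let $\ell(K)$ be the number of leaves with base $K$. If $|K|=k-1$, every component of $G-K$ contains a stub, and exactly $\ell(K)$ components contain just one.

**Lemma 5.2.** *All but at most $3k^2M$ ordered pairs $(u,v)$ of distinct stubs have an admissible link or lie in two leaves with base $N(A_u)$.*

*Proof.* The link $uv$ lowers the slack of $X$ by two if $u,v\in X$, and by one if one endpoint is in $X$ and the other is in $N(X)$. It changes no other slack.

We have $s(N[A_u])\le k^2$. Discard the at most $2k^2M$ pairs with $v\in N[A_u]$ or $u\in N[A_v]$. Any other pair with an inadmissible link lies in a set $X$ with $\sigma(X)\le1$. Put $A=A_u$ and $K=N(A)$. By submodularity we may take $X$ maximal among the sets that contain $A$ and have slack at most $1$.

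Two distinct such maximal sets have a union of slack at least $2$. Their intersection is therefore tight, and so equals $A$. It follows that at most $k-1$ of these maximal sets meet $K$. Each has at most $k+1$ stubs, so we may discard the corresponding pairs, at most $k^2$ for each $u$.

Now suppose $X\cap K=\emptyset$. Then $N(X)\supseteq K$, and
$$1\ge\sigma(X)=|N(X)\setminus K|+s(X\setminus A).$$
Since $v\in X\setminus A$, we get $N(X)=K$ and $s(X\setminus A)=1$. So the component of $G-K$ containing $v$ has just one stub, which forces it to have at least $k-1$ neighbors. As $|K|=k-s(A)\le k-1$, this component is a leaf with base $K$, and $s(A)=1$. Finally, $A$ is a union of components of $G-K$, each containing a stub. Hence $A$ is a leaf too. ∎

**Lemma 5.3.** *Suppose $K$ is the base of more than $k$ petals. Then the vertices of $K$ have degree more than $k$ and carry no stubs. If a leaf with base $K$ contains the stub $u$, that leaf equals $A_u$.*

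*Proof.* The degree bound is immediate. Suppose that a tight set $X$ contains a vertex of $K$. Every petal with base $K$ then meets $N[X]$, so it either meets $N(X)$ or lies inside $X$. This allows at most $|N(X)|+s(X)=k$ petals, a contradiction. So no tight set meets $K$, and $K$ carries no stubs.

A leaf is tight, so $A_u$ contains the leaf of $u$. As $A_u$ avoids $K$, we have $N(A_u)\supseteq K$. Tightness gives $N(A_u)=K$ and $s(A_u)=1$, so $A_u$ is a single component of $G-K$. ∎

**Lemma 5.4.** *All bases of at least $\eta M$ petals, together with their petals, can be found in time $O(k(m+n)\log n)$.*

*Proof.* Put $\theta=\eta M/(2k)$. Start with $Z=\emptyset$ and repeat the following $k$ times. Take a spanning forest of $G-Z$, and add to $Z$ every vertex whose removal splits its tree into at least $\theta$ pieces containing stubs.

After repeatedly pruning stub-free vertices of degree one, the forest has at most $M$ vertices of degree one. So each round adds at most $M/(\theta-2)=O(k^2)$ vertices. Thus $|Z|=O(k^3)\le\eta M/2$ throughout.

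Let $K$ be the base of at least $\eta M$ petals, and suppose $K\not\subseteq Z$ at the start of a round. At least $\eta M/2$ of its petals avoid $Z$. For each of them, the forest has a path from a stub of the petal to $K\setminus Z$ whose other vertices lie in the petal. At least $\theta$ of these paths end at the same vertex, through different edges. That vertex joins $Z$. Hence $K\subseteq Z$ at the end.

Now group by base the components of $G-Z$ that are petals. The set $K$ has at least $\eta M/2$ of them, and at most $2/\eta=200k$ bases can have that many. For each such candidate, compute the components of $G$ minus the candidate. ∎

**Choosing the batch.** Let $\ell_1\ge\ell_2$ be the two largest values of $\ell(K)$, attained at distinct sets $K_1,K_2$. Set $\ell_2=0$ if there is no second set. Put $L=4\eta M$ and $r=\lfloor L/(24k)\rfloor\le\eta M/2$. Use the first case below that applies. Lemma 5.4 suffices to determine it.

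1. If $\ell_1\ge0.9M$, pair up $2r$ leaves with base $K_1$. Let $F$ join the stubs of each pair.
2. If $\ell_2\ge4\eta M$, let $Q_i$ be the stubs in leaves with base $K_i$, for $i=1,2$.
3. If $\ell_1\ge8\eta M$, let $Q_1$ be the stubs in leaves with base $K_1$, and let $Q_2$ be all other stubs.
4. If some set $K_0$ is the base of at least $M/(4k)$ buds, let $Q_1=Q_2$ be the stubs in these buds. The two stubs of each such bud form a group.
5. Otherwise, let $Q_1=Q_2$ be the set of all stubs.

All other groups are singletons. In Cases 2–5, obtain $F$ from Theorem 4.1.

We check the hypothesis of that theorem. Always $|Q_1|,|Q_2|\ge L$. The exceptional pairs of Lemma 5.2 and the pairs within one group form an $O(k^4/M)$ fraction of $Q_1\times Q_2$. In Cases 2 and 3, Lemma 5.3 shows that $N(A_u)=K_1$ for $u\in Q_1$, and that no stub of $Q_2$ lies in a leaf with base $K_1$. So all remaining pairs are good. In Cases 4 and 5 we have $|Q_2|\ge50\eta M$ and $\ell_1<8\eta M$. So at most a further $8/50$ of the pairs fail to be good.

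**Lemma 5.5.** *In every case, $F$ is safe.*

*Proof.* By (1) and Theorem 2.2, $\mathrm{opt}(G)\ge M/2$. Hence $\mathrm{opt}(G+F)\ge M/2-r\ge ck^6$, and the formula of Theorem 2.2 holds for $G+F$. It suffices to bound each of its terms by $\mathrm{opt}(G)-|F|$.

Adding edges increases none of $\tau$, $b(K)$ and $\delta(K)$. In particular, the term of $K$ satisfies the required bound whenever $b(K)$ drops by $|F|$.

We use two observations about a set $K$ of size $k-1$. First, if $j$ components of $G-K$ hold at least $h$ stubs between them, then counting the stubs in the other components gives
$$2b(K)\le M+\ell(K)-h+2j.\tag{4}$$
Second, if $K'\not\subseteq K$, then all but at most $k$ of the petals with base $K'$ lie in one component of $G-K$. This is because those that avoid $K$ are all adjacent to any fixed vertex of $K'\setminus K$.

*Case 1.* The value $b(K_1)$ drops by $r$. For $K\ne K_1$, apply (4) with $j=1$ and $h=\ell_1-k$ to get $2b(K)\le M+k+2$. So every term other than that of $K_1$ is at most $M/2+2k$. This is below $\mathrm{opt}(G)-r$, since $\mathrm{opt}(G)\ge\ell_1-1\ge0.9M-1$.

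*The remaining cases.* Here $F$ is admissible, so $t(G+F)\le M-2|F|$, which bounds the first term. Call $K$ *critical* if $b(K)\ge(1/2-\eta)M$. The term of a noncritical set is at most $M/2-\eta M+k\le M/2-|F|$. For a critical set, (4) gives
$$h\le\ell(K)+2\eta M+2j.\tag{5}$$

*Case 2.* Suppose that $K\notin\{K_1,K_2\}$ is critical. By Lemma 5.3, $Q_1$ and $Q_2$ are disjoint. We can therefore apply (5) with $j\le2$ and $h=\ell_1+\ell_2-2k$. Since $\ell(K)\le\ell_2$, this gives $\ell_1\le2\eta M+2k+4$, which is false.

So only $K_1$ and $K_2$ can be critical. Each edge of $F$ joins its own leaf with base $K_1$ to a component of $G-K_1$ that is not such a leaf. Here we use that $K_1$ carries no stubs. Thus $b(K_1)$ drops by $|F|$, and by symmetry so does $b(K_2)$.

*Case 3.* If $K\ne K_1$ were critical, (5) with $j=1$ would give $8\eta M-k\le6\eta M+2$, which is false. As in Case 2, $b(K_1)$ drops by $|F|$.

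*Case 5.* Suppose that $K$ is critical, and let $a$ components of $G-K$ be buds. Counting stubs gives $M\ge3b(K)-2\ell(K)-a$. Since $\ell(K)<8\eta M$,
$$a\ge(1/2-19\eta)M\ge0.31M .$$
These buds have at most $k$ different bases, namely $K$ and its subsets of size $k-2$. So Case 4 would have applied. Hence no set is critical.

*Case 4.* Let $K$ be critical. By (5), no component of $G-K$ has more than $10\eta M+2$ stubs. If $K_0\not\subseteq K$, one component would have at least $2(M/(4k)-k)=50\eta M-2k$ stubs. So $K_0\subseteq K$.

The edges of $F$ pair up $2|F|$ distinct buds with base $K_0$. If $K$ avoids these buds, then $b(K)$ drops by $|F|$.

Otherwise $|K_0|=k-2$ and $K=K_0\cup\{z\}$, where $z$ lies in one of these buds. Work in $G+F$ with its cover $s'$, which has $M'=M-2|F|$ stubs. Every component of $(G+F)-K_0$ has at least two stubs. The component $D$ containing $z$ consists of two buds joined by an edge, and has exactly two stubs.

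Each component of $D-z$ contains a stub. Moreover $\delta(K)\le s'(z)$ in $G+F$, because $\{z\}$ has nonnegative slack and the vertices of $K_0$ have degree more than $k$. So the number of components of $D-z$, plus $\delta(K)$, is at most $2$. The term of $K$ in $G+F$ is therefore at most
$$\frac{M'-2}2+2-1=\frac M2-|F|.\qquad∎$$

**Proof of Theorem 1.1.** First replace $G$ by a sparse certificate [NI92, CKT93]. This is a subgraph with at most $kn$ edges, computable in linear time, that has the same components as $G$ after the removal of any set of fewer than $k$ vertices. The same edge sets therefore augment both graphs.

While a minimum cover has $M\ge Ck^6$ stubs, add a batch as above. By (2), $\mathrm{opt}\le2M\le2kn$. So each batch reduces $\mathrm{opt}$ by an $\Omega(1/k^2)$ fraction in expectation, and the expected number of batches is $O(k^2\log n)$. The graph always has $O(kn)$ edges, so one batch takes expected time $O(k^3n\log n)$.

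At the end, the support $T$ of the cover has $O(k^6)$ vertices, and $\mathrm{opt}=O(k^6)$ by (2). By Lemma 5.1 it suffices to try the $(2k)^{O(k^6)}$ sets of $O(k^6)$ pairs in $T$.

Each side of a deficient triple contains a vertex of $T$. A candidate set is therefore a solution exactly when, after adding it, every two nonadjacent vertices of $T$ are joined by $k$ internally disjoint paths. Augmenting paths check this in time $k^{O(1)}n$. Randomness affects only the running time. ∎

### 5.3 Directed graphs

Compute minimum covers $s^+$ of $G$ and $s^-$ of $G^R$, and let $M$ be the larger of their sizes. Add stubs to the smaller cover until it also has $M$, keeping at most $k$ stubs at each vertex.

**Lemma 5.6.** *If $M\ge Ck^2$, a safe set of expected size $\Omega(\mathrm{opt}(G)/k)$ can be found in expected time $O(k^2(m+n)\log n)$.*

*Proof.* Let $H$ be the disjoint union of $G$ and $G^R$, with the cover formed by $s^+$ and $s^-$. Let $Q_1$ and $Q_2$ be the stubs of $s^+$ and $s^-$, and use singleton groups. The link of $(u,v)$ consists of the arc $uv$ in $G$ and the arc $vu$ in $G^R$.

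The first arc is inadmissible only if $u\in A$ and $v\in N[A]$ for a maximal tight set $A$ of $s^+$. These sets are disjoint, and each has $s^+(A)\le k$ and $s^-(N(A))\le k^2$. For a uniform pair, the probability of this event is at most
$$\sum_A\frac{s^+(A)}M\cdot\frac{s^-(A)+k^2}M\le\frac{k+k^2}M .$$
The second arc is symmetric, so at least half of the pairs are good.

Theorem 4.1 with $L=M$ gives a set $F$ of at most $M/(24k)$ arcs, of expected size $\Omega(M/k)$. Both $G+F$ and its reverse have covers with $M-|F|$ stubs. By (1) and Theorem 2.1(b), $\mathrm{opt}(G)=M$. Hence $\mathrm{opt}(G+F)\ge M-|F|\ge2k^2$. Applying Theorem 2.1(b) to $G+F$ now gives $\mathrm{opt}(G+F)\le M-|F|$. ∎

**Proof of Theorem 1.2.** Apply Lemma 5.6 until $M<Ck^2$. The expected number of batches is $O(k\log n)$, and the graph has $O(m+kn)$ arcs throughout. Afterwards $\mathrm{opt}(G)=O(k^2)$, and the supports $T^+,T^-$ of the covers have size $O(k^2)$.

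Restrict the linear program of Theorem 2.1(a) to the $d=O(k^4)$ variables indexed by $T^+\times T^-$. By Lemma 5.1 its value is still $\mathrm{opt}(G)$.

To decide whether this value is at most an integer $j$, run the ellipsoid method [GLS88] on the feasible points of $[0,k+1]^d$ with $\sum z\le j+1/2$. If $\mathrm{opt}(G)\le j$, this region contains a cube of side $1/(2d)$.

Given a point $z$ in the box with $\sum z\le j+1/2$, round its coordinates up to multiples of $1/(10d)$, obtaining $\bar z$. If $\bar z$ is feasible, then $\mathrm{opt}(G)\le j+0.6$, and we stop with the answer yes. Otherwise any constraint violated by $\bar z$ is also violated by $z$.

A violated constraint comes from a deficient triple, which has some $u\in A\cap T^+$ and $v\in B\cap T^-$. For each such pair $u,v$, we minimize $|S|+\bar z(A,B)$ by a flow from $u$ to $v_{\rm in}$ in the split network, with extra arcs $p_{\rm out}\to q_{\rm in}$ of capacity $\bar z_{pq}$. Deciding whether this flow reaches $k$ takes at most $10dk$ augmentations.

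We can thus compute $\mathrm{opt}(G)$ in time $k^{O(1)}(m+n)$. Finally, repeatedly try all arcs of $T^+\times T^-$ and add one that lowers $\mathrm{opt}$. Lemma 5.1 guarantees such an arc as long as $\mathrm{opt}>0$, because covers remain covers when arcs are added. ∎

## 6 Property testing

In this section, we prove Theorem 1.3. It is enough to achieve error $O(\epsilon n)$. If $n<Ck^6/\epsilon^2$, we read the whole graph, so assume otherwise. By (1) and Theorems 2.1 and 2.2, up to an additive $O(k^6)$,
$$\mathrm{opt}(G)=\begin{cases}\max\{\tau(G),\tau(G^R)\}&\text{if $G$ is directed},\\[2pt]\max\{\tau(G)/2,\ \max_{|K|=k-1}b(K)\}&\text{if $G$ is undirected}.\end{cases}\tag{6}$$

### 6.1 Estimating $\tau$

Call a nonempty set $P$ *extreme* if $|N(P)|<k$ and every nonempty proper subset of $P$ has more neighbors than $P$. The next lemma uses the random path reversal of [NSY19, FY19], with a stronger conclusion for extreme sets.

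**Lemma 6.1.** *Given $v$, $p$ and $\gamma\in(0,1)$, one can use $(kp/\gamma)^{O(1)}$ queries to output a set $Y$ and the out-neighbor lists of its vertices. Any fixed extreme set $P\ni v$ with $|P|\le p$ is contained in $Y$ with probability at least $1-\gamma$.*

*Proof.* Put $\Lambda=\lceil k(p+k)/\gamma\rceil$. Repeat the following up to $k$ times in the split network with source $v$. Search the residual network until $\Lambda$ in-nodes have been reached, choose one of them uniformly, and push one unit of flow to it.

If a search gets stuck, let $\tilde Y$ be the set of nodes it reached, and output the vertices whose out-nodes lie in $\tilde Y$. If no search gets stuck, output $\emptyset$. This takes $O(k\Lambda^2)$ queries.

With probability at least $1-\gamma$, no chosen node lies in $\hat P$. In that event, after $j$ pushes, each subset of $\hat P$ containing the source has residual capacity equal to its capacity minus $j$. In particular, some search gets stuck after at most $|N(P)|<k$ pushes.

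Every residual arc leaving $\tilde Y\cap\hat P$ stays in $\tilde Y$, so it leaves $\hat P$. Hence the capacity of $\tilde Y\cap\hat P$ is at most that of $\hat P$. This gives $|N(Y\cap P)|\le|N(P)|$. Since $v\in Y\cap P$ and $P$ is extreme, $P\subseteq Y$. ∎

**Lemma 6.2.** *With probability at least $0.9$, $\tau(G)$ can be estimated within $3\epsilon n$ using $(k/\epsilon)^{O(1)}$ queries.*

*Proof.* Let $h(W)$ be the maximum of $\sum_i(k-|N(X_i)|)$ over disjoint nonempty subsets $X_i$ of $W$. This is the Dilworth truncation of an intersecting supermodular function, so it is supermodular [Fra11]. It depends only on the out-neighbor lists of $W$.

Order the vertices by their names. For $v\in Y$, put
$$\mu_Y(v)=h(\{w\in Y:w\le v\})-h(\{w\in Y:w<v\}),$$
and put $\mu_Y(v)=0$ for $v\notin Y$. Then $0\le\mu_Y(v)\le\mu_V(v)\le k$, and $\sum_v\mu_V(v)=\tau(G)$.

Choose a family $\mathcal P$ attaining $\tau(G)$ with the least total size. Its members are extreme. A minimum cover has exactly $\tau(G)$ stubs, so the members of $\mathcal P$ are tight for it and contain its support. Lemma 3.3 with $s=0$ now gives
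$$h(W)=\sum_{P\in\mathcal P}h(W\cap P)\qquad\text{for all }W.$$
Consequently $\mu_V$ vanishes outside $\bigcup\mathcal P$. For $v\in P\subseteq Y$ with $P\in\mathcal P$, we have $\mu_Y(v)=\mu_V(v)$. Also $\sum_{v\in P}\mu_V(v)=k-|N(P)|\le k$.

Sample $v$ uniformly, and obtain $Y$ from Lemma 6.1 with $p=k/\epsilon$ and $\gamma=\epsilon/k$. Members of $\mathcal P$ larger than $p$ contribute at most $kn/p=\epsilon n$ to $\tau(G)$. Failures of Lemma 6.1 lose at most $\gamma kn=\epsilon n$ in expectation. Therefore
$$\tau(G)-2\epsilon n\le n\,\mathbb E[\mu_Y(v)]\le\tau(G).$$
Average $O(k^2/\epsilon^2)$ independent samples. ∎

Applying this lemma to $G$ and $G^R$ proves Theorem 1.3 for directed graphs.

### 6.2 Undirected graphs

By (6), it remains to handle the case in which a set $K$ maximizing $b(K)$ has $b(K)>\tau(G)/2+\epsilon n$.

A component of $G-K$ whose neighborhood is not all of $K$ has at most $k-2$ neighbors. So if $a$ components have neighborhood exactly $K$, then $\tau(G)\ge2b(K)-a$, and hence $a>2\epsilon n$.

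At least $\epsilon n$ of these $a$ components have at most $1/\epsilon$ vertices. Their vertices have degree at most $1/\epsilon+k$. Every vertex of $K$ has degree more than $2\epsilon n>1/\epsilon+k$.

Start a search at a random vertex. Expand only vertices of degree at most $1/\epsilon+k$, and give up if more than $1/\epsilon$ such vertices are found. With probability at least $\epsilon$, the high-degree vertices encountered are exactly $K$. Thus $O(1/\epsilon)$ searches produce a list of sets of size $k-1$ that contains $K$ with probability at least $0.9$.

For each listed set $K'$, estimate $b(K')$ as in [CRT05]. A random vertex scores $1/|D|$ if it lies in a component $D$ of $G-K'$ with $|D|\le1/\epsilon$, and scores $0$ otherwise. The expected score times $n$ is within $\epsilon n$ of $b(K')$. With $O(\epsilon^{-2}\log(2/\epsilon))$ samples per set, all these estimates have error $O(\epsilon n)$ with probability at least $0.9$. Each sample takes $(k/\epsilon)^{O(1)}$ queries.

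Output the maximum of these estimates and half the estimate of $\tau(G)$. By (6), the error is $O(\epsilon n)$ with probability at least $0.7$. This completes the proof of Theorem 1.3. ∎
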